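\documentclass{amsproc}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Space-frequency limiting on the exponential scale]{On the exponential-scale spectrum of space-frequency limiting operators and hole probabilities for the free Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the spectrum of space-frequency limiting operators on the exponential scale, in every dimension, when one region is convex and the other is, for example, Lipschitz. The eigenvalue counting function, the sharp exponent in the uncertainty principle, and the probability that a free Fermi gas leaves a region empty are all given by one obstacle problem for the complex Monge--Amp\`ere operator. No separation of variables is needed. The proof takes Gressman's comparison of discrete and continuous systems \cite{Gr} to exponential accuracy and combines it with a theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW}.
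\end{abstract}
\maketitle

\section{Introduction}

The recent article \cite{KDL} of Kulikov and Dam Larsen studies the eigenvalues $1 > \lambda_1 \geq \lambda_2 \geq \cdots$ of the operator which limits a function on $\R^d$ to a region $A$ in space and to a large region $cB$ in frequency. About $c^d|A||B|$ of them lie near $1$. At a fixed threshold, the correction to this count has order $c^{d-1}\log c$ and is given by the formulas of Landau and Widom \cite{LW} and Sobolev \cite{So}. At the thresholds $e^{-tc}$ and $1-e^{-tc}$, the correction is as large as the main term. This exponential scale governs the best constant $1-\lambda_1$ in the uncertainty principle for $A$ and $cB$. It also governs $\prod_n(1-\lambda_n)$, which is the probability that a free Fermi gas has no particle in $A$. For general regions, \cite{KDL} gives bounds on this scale with unspecified constants.

Exact constants are known when the problem is one-dimensional or separates into one-dimensional problems. For intervals and balls they go back to Fuchs \cite{Fu} and Slepian \cite{Sl64,Sl65}; see \cite{BK,Ku} for uniform estimates. Hole probabilities on the line are treated in \cite{Dy,Wi,DIZ}. Spherical holes in $\R^d$ were studied by Torquato, Scardicchio and Zachary \cite{TSZ}, and their exponent was computed by Gouraud, Le Doussal and Schehr \cite{GLS}. These methods do not apply to a square hole in the planar Fermi gas, and to our knowledge even the existence of the exponent has been open there. Our aim is to prove that all of these limits exist, and to identify them, whenever one of the two regions is convex.

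The idea comes from Gressman's construction of wave packet frames \cite{Gr}. There a lattice sum is compared with an integral by periodization. The aliased terms are charged to the tails of a window built from Ingham's product \cite{In}, and a slight oversampling makes room for that window. We use the comparison in the opposite direction, because here it is the discrete object which is understood: trigonometric polynomials with convex spectrum are sections of a line bundle on a toric variety. The aliasing must now be exponentially small, so the window has to depend on $c$.

Let $\widehat f(\xi) := \int f(x) e^{-2\pi i x\cdot\xi}dx$, and let $\PW_E$ be the space of $f \in L^2(\R^d)$ with $\widehat f$ supported in $E$. Throughout, $B$ is a compact convex set with nonempty interior. Translating $B$ changes none of the eigenvalues, so we take $0$ to be an interior point. Let $Q_c$ be the projection onto $\PW_{cB}$, and let $X_c$ be the determinantal point process with the kernel of $Q_c$. This is the free Fermi gas with Fermi sea $cB$. For a bounded, real, compactly supported $w$, put
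\begin{equation}\label{Ddef}
D_c(w) := c^{-d-1} \log\det \bigl( Q_c e^{cw} Q_c|_{\PW_{cB}} \bigr) = c^{-d-1}\log \mathbb{E} \exp \Bigl( c\sum_{x \in X_c} w(x) \Bigr).
\end{equation}
This is nondecreasing in $w$. The symbol $C_c$ denotes the real continuous functions of compact support on $\R^d$.

Write $z = x+iy \in \C^d$ and $H(z) = H(y) := 4\pi \max_{\xi\in B} (-\xi\cdot y)$. Let $\cL$ be the class of plurisubharmonic (psh) functions $u$ on $\C^d$ with $u - H$ bounded above. It contains $c^{-1}\log|f|^2$ for every nonzero $f\in\PW_{cB}$. Given a bounded $w$ on $\R^d$, call $u \in \cL$ a \emph{competitor} for $w$ if $u \leq -w$ on $\R^d$, and define
\[ U_w := \sup\{ u : u \text{ is a competitor for } w \}, \qquad \mu_w := \frac{1}{d!}\Bigl( \frac{i}{2\pi}\partial\bar\partial U_w \Bigr)^d. \]
The measure is taken in the sense of Bedford and Taylor, and $U_w$ will be continuous whenever it is used. The normalization is such that $w=0$ gives $U_w = H$ and $\mu_w = |B|\,dx$ on $\R^d$. Our first theorem concerns continuous weights.

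\begin{theorem}[Determinants with exponential weights]\label{detthm}
For every $w \in C_c$, the function $U_w$ is continuous and psh, $\mu_w$ is supported on $\R^d$, and $\Psi(w) := \lim_{c\to\infty} D_c(w)$ exists. One has $\Psi(0)=0$ and
\begin{equation}\label{variation}
\Psi(w+v) - \Psi(w) = \int_0^1 \int_{\R^d} v \, d\mu_{w+sv}\, ds \qquad \text{for all } w,v\in C_c.
\end{equation}
In particular, $\Psi$ is G\^ateaux differentiable with derivative $\mu_w$.
\end{theorem}

The closest earlier results are those of Berman and Boucksom \cite{BB}, of the same authors with Witt Nystr\"om \cite{BBW}, and of Berman \cite{Be}. They give the analogous asymptotics and large deviations for finite-dimensional spaces of sections over compact manifolds; see also \cite{BBL} for polynomials associated with a convex body. One of these results is the deep input to our proof. They do not apply directly to $\PW_{cB}$, which is infinite-dimensional and has $\mu_w$ of infinite mass. Monge--Amp\`ere masses also count singular values in the solution of Kolmogorov's width problem; see \cite{BN} and its references.

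To pass to a sharp cutoff in space, we need a mild condition on its boundary. A nonempty bounded open set $A$ will be called \emph{accessible} if $|\partial A| = 0$ and each point of $\partial A$ is an endpoint both of an open segment in $A$ and of an open segment in $\R^d\setminus\overline A$. Bounded Lipschitz domains are accessible. For $t\in\R$, let $U^t$ and $\mu^t$ denote $U_w$ and $\mu_w$ for $w = t\one_A$, and set
\[ m(t) := \begin{cases} \mu^t(\overline A) & t \geq 0, \\ \mu^t(A) & t<0. \end{cases} \]
Thus $m(0) = |A||B|$. Finally, let
\[ V := \sup\{ u\in\cL : u \leq 0 \text{ on } \R^d\setminus A\}, \qquad \gamma := \sup_{\R^d} V. \]

\begin{theorem}[The spectrum on the exponential scale]\label{mainthm}
Let $A$ be accessible, and let $\lambda_n$ be the eigenvalues of $\one_A Q_c \one_A$. Then $0<\gamma<\infty$, each $U^t$ is continuous, and $V = U^t$ for $t \leq -\gamma$. The function $m$ is continuous and nondecreasing, and it is positive exactly on $(-\gamma,\infty)$. As $c\to\infty$:
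\begin{enumerate}
\item For every $t \in \R$, $\ c^{-d}\,\#\{ n : \lambda_n > (1+e^{ct})^{-1} \} \to m(t)$.
\item $c^{-1}\log(1-\lambda_1) \to -\gamma$.
\item The probability of a hole satisfies
\[ c^{-d-1}\log \mathbb{P}(X_c\cap A = \emptyset) = c^{-d-1}\sum_n \log(1-\lambda_n) \to -\int_{-\gamma}^0 m(t)\,dt. \]
\item Conditionally on $X_c\cap A = \emptyset$, one has $c^{-d}\sum_{x\in X_c} v(x) \to \int v\,d\mu^{-\gamma}$ in probability for every $v\in C_c$.
\end{enumerate}
\end{theorem}

Positive $t$ describes the eigenvalues near $e^{-ct}$, and negative $t$ those near $1-e^{-c|t|}$. The proof also shows that $D_c(t\one_A)\to\int_0^t m$. By the G\"artner--Ellis theorem, $c^{-d}\#(X_c\cap A)$ therefore obeys a large deviation principle with speed $c^{d+1}$, whose rate function is the Legendre transform of this limit.

The eigenvalues are unchanged when $A$ and $B$ are exchanged. Hence the first three conclusions also cover a convex hole together with an arbitrary accessible Fermi sea. We do not treat the case in which neither region is convex, and we obtain no rate of convergence.

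As a sample application, consider the exponent $\gamma$ for symmetric convex bodies. Restriction to lines bounds it by a one-dimensional exponent. The next proposition shows that this bound is attained for the Fermi sphere, but not in general.

\begin{proposition}[The exponent for symmetric convex bodies]\label{polarprop}
Let $A$ and $B$ be convex and symmetric about the origin, with $A$ open, bounded and nonempty. Put $\|x\| := \max_{\xi\in B}\xi\cdot x$, and let $r$ be the largest number with $\{\|x\|<r\}\subset A$. Then $\gamma\leq 4\pi r$, with equality if $B$ is an ellipsoid. If $A = \{\|x\|<1\}$, equality holds only if $B$ is an ellipsoid.
\end{proposition}

Since the Hofer--Zehnder capacity of $A\times B$ is $4r$ \cite{AKO}, the exponent is not determined by this capacity when $d\geq2$.

\begin{proof}[Proof of Proposition \ref{polarprop}]
Here $H(y) = 4\pi\|y\|$. Choose $v$ with $\|v\|=1$ and $rv\in\partial A$. By symmetry and convexity, each set $\{s : x+sv\in A\}$ is an interval of length at most $2r$. Lemma \ref{slitlemma} in Section \ref{envsec} then gives $\gamma\leq4\pi r$.

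If $B$ is an ellipsoid, a linear change of variables makes it the unit ball. The function $\Re\sqrt p = ((|p|+\Re p)/2)^{1/2}$ is subharmonic in $p \in \C$, so $u(z) := 4\pi\Re\sqrt{r^2-z\cdot z}$ is psh. The formula for $\Re \sqrt p$ gives $u \leq 4\pi(r+\|y\|)$. Moreover $u(x)=0$ for real $x$ with $\|x\|\geq r$, and $u(0) = 4\pi r$. Hence $\gamma = 4\pi r$.

Now suppose that $A = \{\|x\|<1\}$ and $V(x_0) = 4\pi$ at some $x_0 \in A$. By Lemma \ref{slitlemma}, $\{s : x_0+sv\in A\} = (-1,1)$ whenever $\|v\|=1$, which forces $x_0=0$. The function $V(\zeta v) - 4\pi\Re\sqrt{1-\zeta^2}$ is then subharmonic and nonpositive on the slit plane of that lemma, and it vanishes at $\zeta = 0$. It vanishes identically, so
\[ V(\zeta x) = 4\pi \Re\sqrt{1-\zeta^2\|x\|^2} \qquad \text{for } x\in\R^d,\ |\zeta|\,\|x\|<1. \]
Fix $x,x'\in\R^d$ and put $p(\theta) := x\cos\theta + x'\sin\theta$. For $n\geq2$ and real $\alpha$, the curve $\epsilon e^{i(\alpha+n\theta)}p(\theta)$ is the boundary of a polynomial disc centered at $0$. Applying the sub-mean value inequality to $V$ on this disc and letting $\epsilon\to0$ gives
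\[ \int_0^{2\pi}\cos(2\alpha+2n\theta)\,\|p(\theta)\|^2\,d\theta\leq0. \]
As $\alpha$ is arbitrary, these integrals vanish. The $\pi$-periodic function $\|p\|^2$ is therefore a combination of $1$, $\cos2\theta$ and $\sin2\theta$. Its values at $0$ and $\pi/2$ have the same sum as its values at $\pm\pi/4$, which is the parallelogram law.
\end{proof}

The remaining sections are arranged as follows. Section \ref{persec} compares determinants on $\R^d$ with determinants on a large torus, and Section \ref{envsec} makes the same comparison for the envelopes $U_w$. Section \ref{detsec} combines the two to prove Theorem \ref{detthm}. Section \ref{discsec} replaces the weights $t\one_A$ by continuous ones, and Section \ref{mainsec} deduces Theorem \ref{mainthm}.

\section{Periodic band limiting as an approximation of continuous band limiting}
\label{persec}

This section adapts the comparison in Section 2 of \cite{Gr}, which itself builds on \cite{HLW}. Periodization is also the basis of Nazarov's uncertainty principle \cite{Na}.

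Let $\Omega_T := [-T/2,T/2]^d$, and let $\cP^T_E$ be the space of trigonometric polynomials with frequencies in $E\cap T^{-1}\Z^d$. We regard it as a subspace of $L^2(\R^d)$ by restricting to $\Omega_T$ and extending by zero. For $w$ supported in $\Omega_T$ and a convex body $\Pi$, define $D_c^{T,\Pi}(w)$ by the determinant in \eqref{Ddef}, with $\cP^T_{c\Pi}$ in place of $\PW_{cB}$.

\begin{theorem}[Comparing periodic and continuous determinants]\label{compthm}
Let $w\in C_c$ and $\epsilon>0$. There are $\eta>0$ and $T_0$ such that
\[ \limsup_{c\to\infty}\bigl|D_c(w) - D_c^{T,\Pi}(w)\bigr|\leq\epsilon \]
whenever $T\geq T_0$ and $(1-\eta)B\subset\Pi\subset(1+\eta)B$. Moreover, $D_c(w)-D_{c'}(w)\to0$ when $c\to\infty$ and $c'/c\to1$.
\end{theorem}

Fix a cube $I = [-\ell,\ell]^d$ and a number $M$. For the rest of the section, weights are supported in $I$ and satisfy $|w|\leq M$, and we take $T\geq\max\{1,2\ell\}$ and $c\geq1$. Write $\|f\|$ for the $L^2$ norm and $\|f\|_w^2 := \int|f|^2e^{cw}$. For a closed subspace $\cH \subset L^2(\R^d)$, put
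\[ \theta_j^\pm(\cH,w) := \max\Bigl\{0,\ \sup_{\substack{F\subset\cH\\ \dim F=j}}\ \min_{f\in F\setminus\{0\}} \pm\frac1c\log\frac{\|f\|_w^2}{\|f\|^2}\Bigr\}\in[0,M]. \]
For the spaces in question, the compression of $e^{cw}$ to $\cH$ is the identity plus a trace class operator. By the min-max principle, its eigenvalues other than $1$ are those of the numbers $e^{\pm c\theta_j^\pm}$ which differ from $1$. The normalized logarithm of its determinant is thus $c^{-d}\sum_j(\theta_j^+-\theta_j^-)$. Clearly
\begin{equation}\label{lip}
|\theta_j^\pm(\cH,w)-\theta_j^\pm(\cH,w')|\leq\|w-w'\|_\infty.
\end{equation}
Theorem \ref{compthm} rests on two lemmas.

\begin{lemma}[Periodization with exponentially small aliasing]\label{transfer}
Given $\epsilon,\eta>0$, there is $T_0$ with the following property. If $T\geq T_0$, if $c$ is large, and if $E,E'$ are compact sets with $E+\eta B\subset E'$, then for every $j$ and both signs,
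\[ \theta_j^\pm(\cP^T_{cE'},w)\geq\theta_j^\pm(\PW_{cE},w)-\epsilon, \qquad \theta_j^\pm(\PW_{cE'},w)\geq\theta_j^\pm(\cP^T_{cE},w)-\epsilon. \]
\end{lemma}

\begin{lemma}[The number of relevant eigenvalues]\label{apriori}
There is $C_0 = C_0(B,I,M)$ such that, for $\cH = \PW_{cE}$ or $\cH = \cP^T_{cE}$ with $E\subset2B$ compact,
\[ \sum_{j>C_0c^d}\bigl(\theta_j^+(\cH,w)+\theta_j^-(\cH,w)\bigr)\leq1. \]
\end{lemma}

We first deduce the theorem. Choose $I$ so that $w$ is supported in $I/2$, and let $M := 2\|w\|_\infty$. Choose $\eta\leq1/4$ so that $\|w(\cdot/s)-w\|_\infty\leq\epsilon$ for $s=1\pm2\eta$. Dilation gives $\theta_j^\pm(\PW_{scB},w) = \theta_j^\pm(\PW_{cB},w(\cdot/s))$. Apply Lemma \ref{transfer} to the pairs $((1-2\eta)B,\Pi)$ and $(\Pi,(1+2\eta)B)$, and use \eqref{lip}. For large $c$ this gives
\[ |\theta_j^\pm(\cP^T_{c\Pi},w)-\theta_j^\pm(\PW_{cB},w)|\leq2\epsilon \quad \text{for all } j. \]
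By Lemma \ref{apriori}, $|D_c(w)-D_c^{T,\Pi}(w)|\leq4C_0\epsilon+2c^{-d}$, and the first assertion follows after renaming $\epsilon$.

For the second assertion, dilation gives $D_c(w) = (c'/c)^{d+1}D_{c'}(w')$, where $w'(x) := (c/c')w(c'x/c)$ tends uniformly to $w$. By \eqref{lip} and Lemma \ref{apriori}, $D_{c'}(w)$ is bounded and $D_{c'}(w')-D_{c'}(w)\to0$.

The window in Lemma \ref{transfer} is Ingham's product with finitely many equal factors, as in the cutoff functions of Ehrenpreis. Its building block is
\[ s_\delta(z) := \prod_{i=1}^d\frac{\sin\pi\delta z_i}{\pi\delta z_i}. \]
This entire function has spectrum in $[-\delta/2,\delta/2]^d$, tends to $1$ locally uniformly as $\delta\to0$, and satisfies
\begin{equation}\label{sinc}
|s_\delta(z)|\leq e^{\pi\delta|y|_1}\min\{1,(\pi\delta|z|_\infty)^{-1}\}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{transfer}]
Let $N := \lceil c\rceil$ and $\varphi := s_\delta^N$. Choose $\delta$ so small that $[-\delta,\delta]^d\subset\eta B$ and $s_\delta \geq e^{-\epsilon/8}$ on $I$. Then $\varphi$ has spectrum in $c\eta B$, $|\varphi|\leq1$ on $\R^d$, and $\varphi\geq e^{-\epsilon c/4}$ on $I$.

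For $x\in\Omega_T$ and $k\in\Z^d\setminus\{0\}$, we have $|x+Tk|_\infty\geq T|k|_\infty/2$. If $\pi\delta T/2\geq e^{M+\epsilon+1}$ and $c$ is large, \eqref{sinc} gives
\begin{equation}\label{alias}
\sum_{k\neq0}|\varphi(x+Tk)|^2\leq\Bigl(\frac{2}{\pi\delta T}\Bigr)^{2N}\sum_{k\neq0}|k|_\infty^{-2N}\leq\tau^2, \qquad \tau := e^{-(M+\epsilon)c}.
\end{equation}

For $f\in\PW_{cE}$, let $Jf := \sum_k(\varphi f)(\cdot+Tk)$. Since $\varphi f$ is integrable with spectrum in $cE'$, we have $Jf\in\cP^T_{cE'}$. For $f\in\cP^T_{cE}$, let $Jf\in\PW_{cE'}$ be the product of $\varphi$ with the periodic extension of $f$. In both cases, as elements of $L^2(\R^d)$,
\[ Jf = \varphi\one_{\Omega_T}f+g, \qquad \|g\|\leq\tau\|f\|. \]
In the first case this follows from \eqref{alias} and Cauchy--Schwarz applied to the terms $k\neq0$. In the second it follows by integrating \eqref{alias} against $|f|^2$. Note that $\|g\|_w\leq e^{-cM/2-\epsilon c}\|f\|$.

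Let $\|f\|=1$ and $\epsilon<\theta\leq M$. Suppose first that $\|f\|_w^2\geq e^{c\theta}$. Since $w=0$ off $I$, we have $\int_I|f|^2e^{cw}\geq e^{c\theta}/2$ for large $c$. Hence
\[ \|Jf\|_w\geq\tfrac12e^{c\theta/2-\epsilon c/4}, \qquad \|Jf\|\leq2. \]
Suppose instead that $\|f\|_w^2\leq e^{-c\theta}$. Then $\int_I|f|^2\geq1/2$ for large $c$, and hence
\[ \|Jf\|\geq\tfrac12e^{-\epsilon c/4}, \qquad \|Jf\|_w\leq2e^{-c\theta/2}. \]
In either case $Jf\neq0$, and $\pm\log(\|Jf\|_w^2/\|Jf\|^2)\geq c(\theta-\epsilon)$ for large $c$, with the corresponding sign. Applying $J$ to the subspaces in the definition of $\theta_j^\pm$ proves the lemma when $\theta_j^\pm>\epsilon$. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
In terms of Fourier data, the restriction map $\rho:\cH\to L^2(I)$ has the kernel $e^{2\pi ix\cdot\xi}$ on $I\times cE$. The measure in $\xi$ is Lebesgue measure, or $T^{-d}$ times counting measure on $T^{-1}\Z^d$, and has total mass $O(c^d)$. We have $|2\pi x\cdot\xi|\leq Rc$ for some $R = R(B,I)$.

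Let $n := \lceil Kc\rceil$ with $K\geq e^2R$. The Taylor polynomial of the kernel of degree $n-1$ has rank at most $n^d$, and the remainder is at most $(eRc/n)^n\leq e^{-Kc}$. So on a subspace of codimension at most $n^d$, the squared Hilbert--Schmidt norm of $\rho$ is $O(c^de^{-2Kc})$. If $K$ is large in terms of $B$, $I$ and $M$, the compression of $\rho^*(e^{cw}-1)\rho$ to that subspace has trace norm at most $1/2$. By interlacing,
\[ \sum_{j>n^d}\bigl(|e^{c\theta_j^+}-1|+|e^{-c\theta_j^-}-1|\bigr)\leq\tfrac12. \]
Since $|\log(1+s)|\leq2|s|$ for $|s|\leq1/2$, the lemma holds with $C_0 := (K+1)^d$.
\end{proof}

\section{Plurisubharmonic envelopes of exponential type}
\label{envsec}

We use four standard facts about the Monge--Amp\`ere measure of a continuous psh function $U$; see \cite{BT,Kl}.
\begin{enumerate}
\item[(i)] Its mass on a compact set is bounded in terms of a bound for $|U|$ on a neighborhood of that set.
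\item[(ii)] It is weakly continuous under locally uniform convergence of $U$.
\item[(iii)] For any ball, there is a continuous psh $\widetilde U\geq U$ which equals $U$ outside the ball and whose measure vanishes inside it.
\item[(iv)] If the measure vanishes on an open set $O$, if $u$ is psh on $O$, and if $\{u\geq U\}$ is a compact subset of $O$, then $u\leq U$ on $O$.
\end{enumerate}

\begin{lemma}[Basic properties of envelopes]\label{envlemma}
For bounded $w$ and $w'$, one has $H-\sup w\leq U_w\leq H-\inf w$ and $|U_w-U_{w'}|\leq\|w-w'\|_\infty$. If $w$ is uniformly continuous, then $U_w$ is continuous. Whenever $U_w$ is continuous, it is itself a competitor, $\mu_w$ is supported on $\R^d$, and $U_w(x) = -w(x)$ at each point $x$ of the support at which $w$ is continuous.
\end{lemma}

\begin{proof}
The function $H-\sup w$ is a competitor, and the Lipschitz bound is immediate. If $u$ is a competitor, then $u(x+\zeta y)-H(y)\Im\zeta$ is subharmonic and bounded above for $\Im\zeta>0$. The maximum principle gives $u\leq H-\inf w$. For continuous $w$ it gives
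\[ u(x+iy)\leq H(y)-\frac1\pi\int_\R\frac{w(x+sy)}{1+s^2}\,ds. \]
If $w$ is uniformly continuous, it follows that $u(x+a)\leq-w(x)+\omega(|a|)$ for $x\in\R^d$ and $a\in\C^d$, where $\omega$ is independent of $u$ and $\omega(0+)=0$. Thus $u(\cdot+a)-\omega(|a|)$ is a competitor, so $U_w(z+a)\leq U_w(z)+\omega(|a|)$, and $U_w$ is continuous.

A continuous supremum of psh functions is psh, so a continuous $U_w$ is a competitor. Suppose that $z_0\notin\R^d$, or that $z_0$ is a continuity point of $w$ with $U_w(z_0)<-w(z_0)$. Apply (iii) on a small ball about $z_0$. By the maximum principle the resulting function is still a competitor, so it equals $U_w$. Hence $\mu_w$ vanishes near $z_0$.
\end{proof}

For $w\in C_c$ and large $T$, let $w^T$ be the $T$-periodic function which equals $w$ on $\Omega_T$. A superscript $\Pi$ on $H$, $\cL$, $U$ or $\mu$ indicates that $B$ has been replaced by $\Pi$.

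\begin{lemma}[Periodic envelopes converge]\label{locality}
Let $w\in C_c$, and let $\Pi_T$ be convex bodies with $(1-1/T)B\subset\Pi_T\subset(1+1/T)B$. Then $U^{\Pi_T}_{w^T}\to U_w$ locally uniformly on $\C^d$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $(B_1,w_1)$ and $(B_2,w_2)$ be the pairs $(B,w)$ and $(\Pi_T,w^T)$, in either order, and let $U_1,U_2$ be their envelopes. Put $M := \|w\|_\infty$, and fix a compact set $Z\subset\C^d$ and $\sigma\in(0,1)$. Choose $\delta$ so small that $\log|s_\delta|^2\geq-\sigma$ on $Z$ and
\[ (1-\sigma)H^{B_1}(y)+2\pi\delta|y|_1\leq H^{B_2}(y) \]
for all $y$ and all large $T$. By \eqref{sinc}, the function
\[ u := (1-\sigma)U_1+\log|s_\delta|^2-\sigma M \]
belongs to $\cL^{B_2}$. On $\Omega_T$ it is at most $-w_1 = -w_2$. On $\R^d\setminus\Omega_T$ it is at most $M-2\log(\pi\delta T/2)$, which is below $-M$ for large $T$. Therefore $U_2\geq(1-\sigma)U_1-\sigma(1+M)$ on $Z$. Both envelopes are bounded on $Z$ uniformly in $T$, and $\sigma$ is arbitrary.
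\end{proof}

\begin{lemma}[Restriction to a line]\label{slitlemma}
Let $u\in\cL$ satisfy $u\leq0$ on $\R^d\setminus A$. Let $x,v\in\R^d$ with $v\neq0$, and suppose that $\{s : x+sv\in A\}\subset(\alpha-a,\alpha+a)$. Then
\[ u(x+\zeta v)\leq\max\{H(v),H(-v)\}\,\Re\sqrt{a^2-(\zeta-\alpha)^2} \qquad \text{for all } \zeta\in\C. \]
\end{lemma}

\begin{proof}
The function $\Re\sqrt{a^2-(\zeta-\alpha)^2}$ is continuous, vanishes on the two real rays $|\zeta-\alpha|\geq a$, and is harmonic on the plane slit along them. It differs from $|\Im\zeta|$ by at most $a$. The left side minus the right side is thus subharmonic and bounded above on the slit plane, with nonpositive upper limits on the slits. The Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

\section{Proof of Theorem \ref{detthm}}
\label{detsec}

We first record a Bernstein--Markov inequality, which is needed both on the torus and on $\R^d$.

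\begin{lemma}[Weighted suprema]\label{bmlemma}
Let $w \in C_c$ and $\epsilon>0$. For all large $c$, every $f\in\PW_{cB}$ satisfies $\sup|f|^2e^{cw}\leq e^{\epsilon c}\int|f|^2e^{cw}$. For fixed $T$ and $\Pi$, the same holds for $f\in\cP^T_{c\Pi}$ and continuous $T$-periodic $w$.
\end{lemma}

\begin{proof}
Convolving $e^{w/2}$ with a Fej\'er kernel gives a bounded $q>0$ with bounded spectrum, periodic if $w$ is, such that $|\log q^2-w|\leq\epsilon/4$. The function $g := fq^{\lceil c\rceil}$ has spectrum in a cube of side $O(c)$, so $\sup|g|^2\leq Cc^d\int|g|^2$. The ratio of $|g|^2$ to $|f|^2e^{cw}$ lies between $C^{-1}e^{-\epsilon c/4}$ and $Ce^{\epsilon c/4}$.
\end{proof}

\begin{proposition}[Berman--Boucksom--Witt Nystr\"om, toric case]\label{bbwprop}
Let $T$ and $q$ be positive integers. Let $\Pi$ be a polytope with $0$ in its interior such that $qT\Pi$ has integer vertices, and let $w$ be continuous and $T$-periodic. Put $\rho_{c,w} := \sum_i|F_i|^2e^{cw}$, where $(F_i)$ is a basis of $\cP^T_{c\Pi}$ which is orthonormal in $L^2(\Omega_T,e^{cw}dx)$. Then $c^{-d}\rho_{c,w}\,dx\to\mu^\Pi_w$ weakly on $\R^d/T\Z^d$ as $c\to\infty$ through multiples of $q$.
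\end{proposition}

\begin{proof}
Theorem B of \cite{BBW} concerns a big line bundle $L$ on a compact complex manifold, a nonpluripolar compact set $K$, a continuous weight, and a measure on $K$ with the Bernstein--Markov property. It states that the Bergman measures of the spaces of sections of $kL$, normalized to have mass one, converge weakly to the equilibrium measure. The latter is the normalized Monge--Amp\`ere measure of the regularized supremum of the psh weights on $L$ which lie below the given weight on $K$.

Take a smooth projective toric variety whose fan refines the normal fan of $qT\Pi$, and the big, globally generated line bundle $L$ defined by this polytope. Let $K$ be the compact torus with Haar measure. In the coordinates $e^{2\pi iz_j/T}$, the sections of $kL$ form $\cP^T_{c\Pi}$ with $c=kq$. The psh weights on $L$ are, up to a fixed factor, the $T$-periodic members of $\cL^\Pi$. Lemma \ref{bmlemma} is the Bernstein--Markov property.

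By Lemma \ref{envlemma}, $U^\Pi_w$ is a periodic competitor, so it is the extremal weight. It differs from $H^\Pi$ by a bounded function, so the two have the same Monge--Amp\`ere mass $T^d|\Pi|$ in each period. Finally, $\dim\cP^T_{c\Pi}\sim c^dT^d|\Pi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detthm}]
The assertions about $U_w$ and $\mu_w$ are in Lemma \ref{envlemma}. Fix $w,v\in C_c$. For each large integer $T$, choose a rational polytope $\Pi = \Pi_T$ as in Lemma \ref{locality}, and a corresponding $q$. Differentiating the logarithm of a Gram determinant gives
\[ D_c^{T,\Pi}(w+v)-D_c^{T,\Pi}(w) = \int_0^1\int_{\Omega_T}v\,c^{-d}\rho_{c,(w+sv)^T}\,dx\,ds. \]
The inner integral is at most $\|v\|_\infty c^{-d}\dim\cP^T_{c\Pi}$ in magnitude. By Proposition \ref{bbwprop} and bounded convergence, the right side tends along multiples of $q$ to
\[ a_T := \int_0^1\int v\,d\mu^{\Pi_T}_{(w+sv)^T}\,ds. \]
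Every $c$ is within $q$ of a multiple of $q$. Both parts of Theorem \ref{compthm} therefore give
\[ \lim_{T\to\infty}\limsup_{c\to\infty}|D_c(w+v)-D_c(w)-a_T| = 0. \]
By Lemma \ref{locality} and (ii), the inner integral in $a_T$ tends to $\int v\,d\mu_{w+sv}$ for each $s$. By (i) it is bounded uniformly in $s$ and $T$. So $D_c(w+v)-D_c(w)$ converges to the right side of \eqref{variation}. Since $D_c(0)=0$, the limit $\Psi$ exists and satisfies \eqref{variation}. Differentiability follows because $s\mapsto\int v\,d\mu_{w+sv}$ is continuous, by Lemma \ref{envlemma} and (ii).
\end{proof}

\section{Discontinuous weights and accessible sets}
\label{discsec}

The main result of this section is Proposition \ref{sharpprop}, which extends Theorem \ref{detthm} to the weights $t\one_A$. Throughout, $A$ is accessible. For $t\neq0$, define weights $w_k\in C_c$, increasing in $k$ and bounded above by $t\one_A$, by
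\begin{equation}\label{wk}
w_k(x) := \begin{cases} t\min\{1,k\dist(x,\R^d\setminus A)\} & t>0, \\ t\max\{0,1-k\dist(x,A)\} & t<0. \end{cases}
\end{equation}

\begin{lemma}[Approximation from below]\label{below}
For $t\neq0$, $U_{w_k}\to U^t$ uniformly on $\C^d$, so $U^t$ is continuous. If $t>0$, then $-t\leq U^t\leq0$ on $\R^d$ and $U^t=-t$ on $\overline A$. If $t<0$, then $0\leq U^t\leq|t|$ on $\R^d$ and $U^t=0$ on $\R^d\setminus A$.
\end{lemma}

\begin{proof}
The continuous functions $U_{w_k}$ decrease to a psh function $U\geq U^t$. A segment is not thin at its endpoints \cite[Section 3.8]{Ra}, so an upper bound for $U$ on an open segment persists at the endpoints.

If $t>0$, then $U\leq-t$ on $A$, and hence on $\overline A$ by accessibility. If $t<0$, then $U\leq0$ off $\overline A$, and hence off $A$. Given $\epsilon>0$, compactness shows that $U_{w_k}-\epsilon$ satisfies the same bound for large $k$. In the second case only points within distance $1$ of $A$ need to be considered, since $w_k=0$ elsewhere. Thus $U_{w_k}-\epsilon$ is a competitor for $t\one_A$, and $U_{w_k}-\epsilon\leq U^t\leq U_{w_k}$. The remaining assertions follow from Lemma \ref{envlemma}.
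\end{proof}

\begin{lemma}[Comparison by envelopes]\label{envcompare}
If $w,w'\in C_c$ and $U_w\leq-w'$ on $\R^d$, then $\Psi(w)\geq\Psi(w')$.
\end{lemma}

\begin{proof}
Let $v := \max\{w,w'\}-w$. For $s\in[0,1]$ we have $w\leq w+sv\leq-U_w$, so $U_{w+sv}=U_w$. On the support of $\mu_w$ one has $w=-U_w\geq w'$, and hence $v=0$. By \eqref{variation}, $\Psi(w) = \Psi(w+v)\geq\Psi(w')$.
\end{proof}

\begin{proposition}[Determinants with a sharp cutoff]\label{sharpprop}
The function $m$ is continuous and nondecreasing, and $D_c(t\one_A)\to\Phi(t) := \int_0^tm(s)\,ds$ for every $t \in \R$. If $t<0$, then $\Phi(t) = \Psi(-U^t|_{\R^d})$.
\end{proposition}

\begin{proof}
Fix $t_0\neq0$ and a cutoff $\beta\in C_c$ with $0\leq\beta\leq1$ and $\beta=1$ on $\overline A$. Put $\chi := -\beta U^{t_0}/t_0\in C_c$. By Lemma \ref{below}, $\one_{\overline A}\leq\chi\leq1$ if $t_0>0$, and $0\leq\chi\leq\one_A$ if $t_0<0$. In both cases $t_0\one_A\leq t_0\chi\leq-U^{t_0}$ on $\R^d$.

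Let $t/t_0\geq1$, so that $t\one_A\leq t\chi$. If $u$ is a competitor for $t\one_A$, then $(t_0/t)u+(1-t_0/t)H$ is one for $t_0\one_A$. It is therefore at most $-t_0\chi$ on $\R^d$, which means that $u\leq-t\chi$ there. Hence
\[ U_{t\chi} = U^t. \]

Let $w_k$ be as in \eqref{wk}. Monotonicity gives $D_c(w_k)\leq D_c(t\one_A)\leq D_c(t\chi)$. Choose a nonnegative $\beta'\in C_c$ equal to $1$ on the supports of $\chi$ and of all the $w_k$. For $\epsilon>0$ and large $k$, Lemma \ref{below} gives $U_{w_k}\leq-t\chi+\epsilon\beta'$ on $\R^d$. By Lemma \ref{envcompare}, $\Psi(w_k)\geq\Psi(t\chi-\epsilon\beta')$. Letting $\epsilon\to0$ shows that
\[ \lim_{c\to\infty}D_c(t\one_A) = \Psi(t\chi). \]
For $t=t_0<0$, the right side is $\Psi(-U^t|_{\R^d})$.

For $t/t_0>1$, this limit has the continuous derivative $\int\chi\,d\mu^t$. Apply Lemma \ref{envlemma} to both $t\chi$ and $t\one_A$. At points of the support of $\mu^t$ outside $\partial A$, it gives $t\chi=-U^t=t\one_A$. On $\partial A$, $\chi$ equals $1$ if $t>0$ and $0$ if $t<0$. So the derivative is $m(t)$. As $t_0$ is arbitrary, this holds for all $t\neq0$.

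As $t\to0$, $U^t\to H$ uniformly, so $\mu^t\to|B|\,dx$ weakly. Since $|\partial A|=0$, $m$ is continuous at $0$ as well. Finally,
\begin{equation}\label{product}
D_c(t\one_A) = c^{-d-1}\sum_n\log(1-\lambda_n+\lambda_ne^{ct})
\end{equation}
is convex in $t$ and vanishes at $t=0$. Its limit is therefore convex and continuous. It follows that the limit is $\Phi$ and that $m$ is nondecreasing.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}
\label{mainsec}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We begin with the counting function. Put
\[ p_n(t) := \frac{\lambda_ne^{ct}}{1-\lambda_n+\lambda_ne^{ct}}, \qquad N_c(t) := \#\{n : p_n(t)>1/2\}, \]
so that $N_c(t)$ is the count in (1). The derivative of \eqref{product} is $c^{-d}\sum_np_n(t)$. It converges to $m(t)$, because these convex functions converge to the differentiable function $\Phi$.

Let $h>0$. If $p_n(t)>1/2$, then $p_n(t+h)\geq(1+e^{-ch})^{-1}$. If $p_n(t)\leq1/2$, then $p_n(t-h)\leq2e^{-ch}p_n(t)$. Hence
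\[ \sum_np_n(t-h)-2e^{-ch}\sum_np_n(t)\leq N_c(t)\leq(1+e^{-ch})\sum_np_n(t+h). \]
Dividing by $c^d$ and letting first $c\to\infty$ and then $h\to0$ proves (1).

Next we bound $1-\lambda_1$ from below. Since $H$ is admissible in the definition of $V$, we have $\gamma\geq0$. Since $A$ is bounded, Lemma \ref{slitlemma} gives $\gamma<\infty$. The definition of $\gamma$ now shows that $V=U^t$ for all $t\leq-\gamma$.

Take $t=-\gamma-1$ and $\epsilon\in(0,1/4)$. By Lemma \ref{below}, we may fix $k$ so that $U_{w_k}\leq\gamma+\epsilon$ on $\R^d$. Let $f\in\PW_{cB}$ satisfy $\|f\|=1$ and $\int_A|f|^2=\lambda_1$. Then $\int|f|^2e^{cw_k}\leq\kappa := 1-\lambda_1+e^{ct}$. By Lemma \ref{bmlemma}, $c^{-1}\log(|f|^2/\kappa)-\epsilon$ is a competitor for $w_k$ when $c$ is large. It follows that $|f|^2\leq\kappa e^{c(\gamma+2\epsilon)}$ on $\R^d$, and so
\[ \lambda_1\leq|A|\,e^{c(\gamma+2\epsilon)}\bigl(1-\lambda_1+e^{-c(\gamma+1)}\bigr). \]
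Since $m(0)>0$, (1) gives $\lambda_1>1/2$ for large $c$. We conclude that
\begin{equation}\label{gaplower}
1-\lambda_1\geq e^{-c(\gamma+3\epsilon)} \qquad \text{for all large } c.
\end{equation}
By (1) and continuity, $m(t)=0$ for $t\leq-\gamma$. In particular $\gamma>0$.

For the opposite inequality, suppose that $t<0$ and $m(t)=0$. Then $\mu^t$ vanishes on the open set $O := (\C^d\setminus\R^d)\cup A$. Given $\sigma\in(0,1)$, take $\delta$ so small that $2\pi\delta|y|_1\leq\sigma H(y)$, and put
\[ u := (1-\sigma)V+\log|s_\delta|^2-\sigma. \]
We have $V\leq H+\gamma$ and $U^t\geq H$, so \eqref{sinc} gives
\[ u-U^t\leq\gamma-2\log(\pi\delta|z|_\infty). \]
Also $u\leq-\sigma<0=U^t$ on $\R^d\setminus A$. Thus $\{u\geq U^t\}$ is a compact subset of $O$, and (iv) gives $u\leq U^t$. Letting $\delta\to0$ and then $\sigma\to0$ yields $V\leq U^t\leq|t|$ on $\R^d$, so $t\leq-\gamma$.

Hence $m(t)>0$ for every $t>-\gamma$. For such $t$ and large $c$, (1) gives $1-\lambda_1<e^{ct}$. Together with \eqref{gaplower}, this proves (2).

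For (3), take $t=-\gamma-1$ again. The hole probability of a determinantal process is $\prod_n(1-\lambda_n)$, and $\sum_n\lambda_n=c^d|A||B|$. By \eqref{product} and \eqref{gaplower},
\[ 0\leq c^{d+1}D_c(t\one_A)-\sum_n\log(1-\lambda_n)\leq\frac{e^{ct}c^d|A||B|}{1-\lambda_1}\to0. \]
By Proposition \ref{sharpprop}, the limit in (3) is therefore $\Phi(t) = -\int_{-\gamma}^0m$. It also equals $\Psi(w)$, where $w := -V|_{\R^d}\in C_c$.

Finally, this $w$ vanishes off $A$ and satisfies $U_w=V$, so $\mu_w=\mu^{-\gamma}$. On the event $X_c\cap A=\emptyset$ we have $\sum_{x\in X_c}w(x)=0$. Let $v\in C_c$ and $s,\epsilon>0$. By Chebyshev's inequality, \eqref{Ddef} and (3), the conditional probability that $c^{-d}\sum_{x\in X_c}v(x)\geq\int v\,d\mu_w+\epsilon$ is at most
\[ \exp\Bigl(c^{d+1}\Bigl[\Psi(w+sv)-\Psi(w)-s\int v\,d\mu_w-s\epsilon+o(1)\Bigr]\Bigr). \]
By Theorem \ref{detthm}, the bracket has a negative limit when $s$ is small. Applying this to both $v$ and $-v$ proves (4).
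\end{proof}

\end{document}
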